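\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Sha}{Sha}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\gen}[1]{\langle #1\rangle}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{step}{Step}

\begin{document}

\title{Embedding problems with simple kernel over local and global fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a global field or a non-archimedean local field, and let $S$ be a finite non-abelian simple group. We show that a homomorphism from the absolute Galois group of $k$ to $\Out(S)$ lifts to $\Aut(S)$ if and only if it lifts on each complex conjugation. This decides every embedding problem with kernel $S$ over $k$. It also gives the Hasse principle for homogeneous spaces of $\SL_n$ with simple geometric stabilizer, as predicted by a conjecture of Colliot-Th\'el\`ene.
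\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field with absolute Galois group $\Gamma_k$, let $G$ be a finite group and let $N\trianglelefteq G$. A Galois extension of $k$ with group $G/N$ is described by an epimorphism $\Gamma_k\to G/N$. The \emph{embedding problem} with kernel $N$ asks whether this map lifts to a homomorphism $\Gamma_k\to G$. As in \cite{ILF}, the lift need not be surjective, so that solutions are Galois algebras. For abelian $N$ the answer is given by a cohomology class. At the other extreme, it depends only on the outer action.

\begin{prop}\label{centreless}
Suppose that $Z(N)=1$, and let $\rho\colon\Gamma_k\to G/N\to\Out(N)$ be the composite map. The embedding problem is solvable if and only if $\rho$ lifts to $\Aut(N)$. In particular, it is solvable if $\Aut(N)$ splits over $N$.
\end{prop}

\begin{proof}
The natural map from $G$ to the fibre product $G/N\times_{\Out(N)}\Aut(N)$ is the identity on $N$ and on $G/N$, so it is an isomorphism.
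\end{proof}

This does not settle the case of a simple kernel, because $\Aut(S)$ fails to split over $S$ for many infinite families of simple groups \cite{LMM}. For such groups a solution may not exist. For example, $M_{10}\setminus{\rm Alt}_6$ contains no involution, so no imaginary quadratic field embeds in a Galois $\mathbb Q$-algebra with group $M_{10}$. Our main result says that all obstructions are of this kind.

\begin{thm}\label{main}
Let $k$ be a global field or a non-archimedean local field, and let $S$ be a finite non-abelian simple group. A continuous homomorphism $\rho\colon\Gamma_k\to\Out(S)$ lifts to $\Aut(S)$ if and only if, for every complex conjugation $c\in\Gamma_k$, the coset $\rho(c)$ contains an element of order at most $2$. In particular, $\rho$ always lifts if $k$ has no real place.
\end{thm}

The proof depends on the classification of the finite simple groups. Table \ref{where} shows where each family is treated.

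\begin{table}[h]
\caption{\label{where}The cases of Theorem \ref{main}.}
\begin{tabular}{ll}
\toprule
$S$ & Reference\\
\midrule
alternating (except ${\rm Alt}_6\cong\PSL_2(9)$), sporadic & Corollary \ref{split}\\
Lie type, with $\Aut(S)$ split over $S$ & Corollary \ref{split}\\
linear and unitary & Theorem \ref{typeA}\\
$B_n(q)$, $C_n(q)$, $D_n(q)$, ${}^2D_n(q)$, $E_6(q)$, ${}^2E_6(q)$, $E_7(q)$ & Theorem \ref{others}\\
${}^2F_4(2)'$ & Theorem \ref{tits}\\
\bottomrule
\end{tabular}
\end{table}

The theorem extends to kernels that are not simple.

\begin{cor}\label{kernels}
Let $k$ be as in Theorem \ref{main}, and consider an embedding problem over $k$ with finite kernel $N$.
\begin{enumerate}
\item If $N$ is a direct product of non-abelian simple groups, the problem is solvable if and only if it is solvable at the real places of $k$.
\item If $N$ has no abelian composition factor and $k$ has no real place, the problem is solvable.
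\end{enumerate}
\end{cor}

Our motivation is the conjecture of Colliot-Th\'el\`ene \cite{CT} that the Brauer--Manin obstruction controls the rational points of rationally connected varieties over number fields. For homogeneous spaces of linear groups, Borovoi \cite{Bor96} treated connected and abelian stabilizers. Demarche and Lucchini Arteche \cite{DLA} reduced the existence of rational points on these spaces to the case of $\SL_n$ with finite stabilizers. Harpaz and Wittenberg \cite{HW} then proved the conjecture for supersolvable stabilizers, and its analogue for zero-cycles in general. We settle the existence of rational points for simple stabilizers.

\begin{cor}\label{homog}
Let $X$ be a homogeneous space of $\SL_n$ over a number field $k$, with finite geometric stabilizer $N$.
\begin{enumerate}
\item If $N$ is a direct product of non-abelian simple groups, then $X(k)\ne\emptyset$ if and only if $X(k_v)\neq\emptyset$ for every real place $v$.
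\item If $N$ has no abelian composition factor and $k$ is totally imaginary, then $X(k)\neq\emptyset$.
\end{enumerate}
\end{cor}

This is a finite counterpart of the results of Kneser, Douai and Borovoi for connected semisimple groups (see \cite{Bor93}). The closest earlier result known to us for finite simple groups is that of Lur'e \cite{Lure}, who obtained a criterion in terms of the infinite places for the kernels $\PSL_2(p^2)$. We quote this work from memory and do not use it. We make no claim about surjective solutions or weak approximation, either of which would solve the inverse Galois problem for $S$.

The method comes from the paper \cite{CLN} of Costantini, Lucchini and Nemmi. They prove that every abelian subgroup of $\Out(S)$ is the image of an abelian subgroup of $\Aut(S)$, which is the analogue of Theorem \ref{main} with $\widehat\Z^r$ in place of $\Gamma_k$. Their idea is to look for the lifts in the normalizer of a torus and to twist them by a Coxeter element $w$. The relation to be satisfied then becomes a linear equation for $1-w$, an operator with very small cokernel. Orthogonal groups are assembled from small blocks of type $A$, and products of simple groups are handled inside a wreath product.

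We apply the same twist to Galois cohomology. Over a local field, it shrinks the obstruction group of a finite torus to a group of prime order, and there are always enough twists to make the obstruction vanish. Over a global field, we glue the local twists together so that Poitou--Tate duality leaves no further obstruction.

The paper is organized as follows. Section \ref{prelim} contains the reductions and the facts that we quote. The arithmetic is in Sections \ref{monomial} and \ref{dihedral}. Section \ref{linear} deals with linear and unitary groups, Sections \ref{lie} and \ref{rest} with the other groups of Lie type, and Section \ref{sectits} with the Tits group. The corollaries are proved in Section \ref{cors}.

\section{Notation and preliminary results}\label{prelim}

Throughout, $k$ is a global field or a non-archimedean local field, and $\Gamma=\Gamma_k$. For a place $v$ of a global field, $\Gamma_v$ is a decomposition group. The involutions of $\Gamma$ are the complex conjugations. For each real place $v$ we write $\Gamma_v=\gen{c_v}$.

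An \emph{extension by $N$} is an exact sequence of profinite groups $1\to N\to E\to\Gamma\to1$ with $N$ finite. A \emph{section} is a continuous homomorphic section, and two sections are \emph{equivalent} if they are $N$-conjugate. An embedding problem is solvable precisely when the extension $G\times_{G/N}\Gamma$ has a section. A \emph{section at $v$} is a section over $\Gamma_v$. We call $E$ \emph{split at infinity} if it has a section at every real place, that is, if every involution of $\Gamma$ lifts to an involution of $E$.

Let $k$ be global, and fix a small open normal subgroup $U$ of $E$ with $U\cap N=1$. Then $E$ is pulled back from $E/U\to\Gal(k_U/k)$, for a finite extension $k_U/k$. We call $E$ \emph{unramified} at $v$ if $k_U/k$ is. If $B\le N$ is normal in $E$, a section of $E/B$ at $v$ is \emph{unramified} if the corresponding map $\Gamma_v\to E/BU$ kills inertia. Such a section lifts to $E$, because $\widehat\Z$ is free.

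\begin{lemma}\label{descent}
Let $E$ be an extension by $N$.
\begin{enumerate}
\item If $E'\le E$ maps onto $\Gamma$ and $|N:N\cap E'|$ is odd, then every section at a real place is equivalent to one with values in $E'$.
\item Let $B\le N$ be normal in $E$. Let $s$ be a section of $E/B$ which, at each real place, is equivalent to the image of a section of $E$. Then the preimage of $s(\Gamma)$ is an extension by $B$ that is split at infinity.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply Sylow's theorem to the preimage of $\gen{c_v}$, which is finite. For (2), an $N$-conjugate of the given local section lies over $s$.
\end{proof}

The next lemma is a form of Shapiro's lemma; see \cite{GK}, and compare the last section of \cite{CLN}.

\begin{lemma}\label{wreath}
Let $E$ be an extension by $N=N_1\times\dots\times N_t$ which permutes the factors. Put $E_i=N_E(N_i)/\prod_{j\ne i}N_j$, an extension of an open subgroup $\Gamma_i$ of $\Gamma$ by $N_i$. If $E$ is split at infinity, so is each $E_i$. If each $E_i$ has a section, so does $E$.
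\end{lemma}

\begin{proof}
An involution of $E$ lying over an element of $\Gamma_i$ normalizes $N_i$, which gives the first claim. For the second we may treat each orbit separately, so let $E$ be transitive on the factors. A transversal of $N_E(N_1)$ in $E$ gives compatible homomorphisms $E\to E_1\wr\Sym(t)$ and $\Gamma\to\Gamma_1\wr\Sym(t)$. The first maps $N$ isomorphically onto the kernel $N_1^t$ of $E_1\wr\Sym(t)\to\Gamma_1\wr\Sym(t)$. Thus $E$ is the pullback of this epimorphism, which splits if $E_1$ does.
\end{proof}

We need the following standard facts, for which we refer to \cite[Chapter I]{Milne} and \cite[Chapters VI--IX]{NSW}. Here $A$ is a finite $\Gamma$-module, $A^\vee=\Hom(A,\mu_\infty)$, and $\Sha^i(k,A)$ is the group of classes that are trivial at all places. In (G3)--(G5) the order of $A$ is prime to $\operatorname{char}k$.

\begin{enumerate}
\item[(G1)] If $\operatorname{char}k=\ell$, every extension by an $\ell$-group has a section.
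\item[(G2)] The map $H^i(k,A)\to\prod_{v\text{ real}}H^i(k_v,A)$ is surjective for $i=1,2$ and bijective for $i=3$.
\item[(G3)] If $k$ is local, $H^2(k,A)$ is dual to $H^0(k,A^\vee)$. Equivalently, it is naturally isomorphic to the group of coinvariants of $A(-1)$.
\item[(G4)] If $k$ is global, $\Sha^2(k,A)$ and $\Sha^1(k,A^\vee)$ are dual, functorially in $A$. Moreover $\sum_v\operatorname{inv}_v(x\cup u)=0$ for $x\in H^2(k,A)$ and $u\in H^0(k,A^\vee)$.
\item[(G5)] If $k$ is global and $\Gamma$ acts on $A$ through a finite quotient $\bar\Gamma$, every element of $\Sha^1(k,A)$ comes from a class in $H^1(\bar\Gamma,A)$ which vanishes on all decomposition groups, and so on all cyclic subgroups.
\end{enumerate}

Now let $S$ be a simple group of Lie type over $\F_q$, with $q=p^m$, other than the Tits group. Write $S=\tilde S/Z(\tilde S)$, where $\tilde S$ is the simply connected version. Then $\Aut(S)$ acts faithfully on $\tilde S$. We have $\Aut(S)={\rm Inndiag}(S)\rtimes\Theta$ and $\Out(S)=D\rtimes\Theta$, where $\Theta$ is generated by field and graph automorphisms and $D={\rm Inndiag}(S)/S$ \cite[Section 2.5]{GLS}. We use the following part of the main theorem of Lucchini, Menegazzo and Morigi \cite{LMM}.

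\begin{thm}\label{lmm}
If $\Aut(S)$ does not split over $S$, then $D\ne1$ and $S$ is one of the following:
\begin{enumerate}
\item a linear or unitary group with $m>1$;
\item $B_n(q)$, $C_n(q)$ or $E_7(q)$ with $p$ odd;
\item $D_n(q)$ with $p$ odd and $m$ even, or ${}^2D_n(q)$ with $p$ odd and $n$ even;
\item $E_6(q)$ or ${}^2E_6(q)$ with $|D|=3$.
\end{enumerate}
\end{thm}

The condition in Theorem \ref{main} is clearly necessary, so only its sufficiency is in question. The automorphism groups of the sporadic groups \cite{Atlas} and of ${\rm Alt}_n$, $n\neq6$, split over their socles. Hence we have the following.

\begin{cor}\label{split}
Theorem \ref{main} holds unless $S$ is the Tits group or appears in Theorem \ref{lmm}.
\end{cor}

It will be convenient to replace $S$ by $\tilde S$.

\begin{lemma}\label{cover}
Let $\rho\colon\Gamma\to\Out(S)$. For each real place $v$, let $x_v\in\rho(c_v)$ satisfy $x_v^2=1$. There is an extension $E$ by $\tilde S$, with outer action $\rho$, in which each $c_v$ lifts to an involution acting on $\tilde S$ as $x_v$. Every section of $E$ gives a lift of $\rho$.
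\end{lemma}

\begin{proof}
We use the Eilenberg--MacLane theory \cite[IV.6]{Brown}, which passes to $\Gamma$ from its finite quotients. Extensions with outer action $\rho$ exist if and only if a certain class in $H^3(k,Z(\tilde S))$ vanishes, and they then form a torsor under $H^2(k,Z(\tilde S))$. Both statements are compatible with restriction to subgroups. Over $\Gamma_v$ we have the extension $\tilde S\rtimes\gen{c_v}$ defined by $x_v$. By (G2), the obstruction therefore vanishes, and $E$ can be chosen with these restrictions. Composing a section with $E\to\Aut(S)$ gives a lift.
\end{proof}

\section{Monomial kernels}\label{monomial}

In this section $\ell$ is an odd prime and $Q=\{x\in\Z^\ell:\sum x_i=0\}$ is the root lattice of type $A_{\ell-1}$. We index the coordinates by $\Z/\ell$, and let $w\in\Sym(\ell)$ be the Coxeter element $i\mapsto i+1$. Then $Q\cong\Z[\zeta_\ell]$, with $w$ acting as $\zeta_\ell$. The map $x\mapsto\sum ix_i$ identifies $Q/(1-w)Q$ with $\Z/\ell$, and the permutation $i\mapsto ri+s$ acts on this quotient as multiplication by $r$.

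We begin with a lemma that will allow us to glue local twists.

\begin{lemma}\label{algebra}
Let $k$ be global, let $\Sigma$ be a non-empty finite set of places, and let $\pi_v\colon\Gamma_v\to\Sym(\ell)$ be given for $v\in\Sigma$. There is a homomorphism $\pi\colon\Gamma\to\Sym(\ell)$ which is conjugate to $\pi_v$ on $\Gamma_v$ for $v\in\Sigma$, and whose inertia groups outside $\Sigma$ are intransitive.
\end{lemma}

\begin{proof}
Consider the space $\mathbb P^\ell$ of binary forms of degree $\ell$, and in it the curve $\mathcal C$ of $\ell$-th powers of linear forms. Each $\pi_v$ is the action on the roots of a separable form over $k_v$. By Krasner's lemma, nearby forms give the same action.

Let $h$ be a separable form which splits over $k$. The lines joining $h$ to $\mathcal C$ cover a set of dimension at most $2<\ell$. By weak approximation, there is a form $g$ outside this set which realizes all the $\pi_v$. The line $\Lambda$ through $g$ and $h$ misses $\mathcal C$. Hence it misses $\mathcal C$ modulo $v$ for all $v$ outside a finite set $\Sigma'\supseteq\Sigma$, which we take to contain the archimedean places.

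Choose $f\in\Lambda(k)$ close to $g$ at the places of $\Sigma$ and close to $h$ at those of $\Sigma'\setminus\Sigma$. Let $\pi$ be the action on its roots. It is trivial on $\Gamma_v$ for $v\in\Sigma'\setminus\Sigma$. For $v\notin\Sigma'$, the roots of $f$ do not all have the same reduction, so inertia is not transitive on them.
\end{proof}

\begin{prop}\label{odd}
Let $M$ be a $\Gamma$-module which is a cyclic $\ell$-group, and put $A=Q\otimes M$. Let $E=E_0\rtimes\Sym(\ell)$ be an extension by $A\rtimes\Sym(\ell)$, where $E_0$ is an extension by the $\Gamma$-module $A$. Then $E$ has a section.
\end{prop}

\begin{proof}
By (G1) we may assume that $\operatorname{char}k\ne\ell$. We have $E/A=\Gamma\times\Sym(\ell)$. For $\pi\colon\Gamma\to\Sym(\ell)$, the preimage in $E$ of the graph of $\pi$ is an extension by the twisted module $A_\pi$. Let $o_\pi\in H^2(k,A_\pi)$ be its class. We look for $\pi$ with $o_\pi=0$.

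\setcounter{step}{0}
\begin{step}
We find $\pi$ when $k$ is local.
\end{step}

If $H^2(k,M)=0$, take $\pi=1$. Otherwise, by (G3), $\Gamma$ acts on $M(-1)$ by scalars congruent to $1$ modulo $\ell$. Put $\bar A=A/(1-w)A$, a group of order $\ell$.

Suppose that $\pi(\Gamma)$ contains $w$ and normalizes $\gen w$. Then some element of $\Gamma$ acts on $A_\pi(-1)$ as $uw$, with $u\equiv1\pmod\ell$. As $\ell$ is odd, $1-u\zeta_\ell$ and $1-\zeta_\ell$ generate the same ideal of $\Z_\ell[\zeta_\ell]$. So (G3) gives
\begin{equation}\label{coxeter}
H^2(k,A_\pi)\cong H^2(k,\bar A_\pi).
\end{equation}

If $\mu_\ell\not\subset k$, let $\pi$ be the action on the roots of $X^\ell-\varpi$, where $\varpi$ is a uniformizer. Its image consists of affine maps. It contains $w$ and a map $i\mapsto ri+s$ with $r\ne1$. Hence $\bar A_\pi(-1)$ has trivial coinvariants, and $o_\pi=0$ by \eqref{coxeter}.

Now let $\mu_\ell\subset k$, and consider $E'=E_0\gen w/(1-w)A$. This is an extension by the abelian group $V=\bar A\times\gen w$. Conjugation by a permutation $i\mapsto ri$, with $r\neq1$, is an automorphism of $E_0/(1-w)A$. It is trivial on $\Gamma$ and acts as $r$ on $\bar A$. So the class of this extension is killed by $r-1$, and is zero.

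Thus $\pi=1$ lifts to a section of $E'$. It follows that the homomorphisms $\pi\colon\Gamma\to\gen w$ that lift to $E'$ form the image of $H^1(k,V)\to H^1(k,\gen w)$. This image has index at most $|H^2(k,\bar A)|\le\ell$, while $|H^1(k,\gen w)|\geq\ell^2$. So some $\pi\ne1$ lifts to $E'$, and $o_\pi=0$ by \eqref{coxeter}.

\begin{step}
When $k$ is global, we find $\pi$ with $o_\pi\in\Sha^2(k,A_\pi)$.
\end{step}

Let $k_1$ be the splitting field of $M^\vee$. At the finite places where $E$ ramifies, choose $\pi_v$ by Step 1. At two further finite places, completely split in $k_1$, choose unramified maps $\pi_v$ sending Frobenius to a transposition and to an $\ell$-cycle. Let $\Sigma$ be the set of all these places, and take $\pi$ as in Lemma \ref{algebra}. Then $\pi(\Gamma_{k_1})=\Sym(\ell)$.

The class $o_\pi$ vanishes at the places of $\Sigma$, and wherever $E$ and $\pi$ are both unramified. It vanishes at the archimedean places because $|A|$ is odd. At any other place $v$, the image of inertia is a non-trivial intransitive normal subgroup of $\pi(\Gamma_v)$. Since $\ell$ is prime, $\pi(\Gamma_v)$ is intransitive, and so has order prime to $\ell$. On $\Gamma_v\cap\ker\pi$, the class $o_\pi$ agrees with that of $E_0$, which vanishes because $E$ is unramified at $v$. By restriction and corestriction, $o_\pi$ vanishes at $v$.

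\begin{step}
We show that $\Sha^2(k,A_\pi)=0$.
\end{step}

Let $B=A_\pi^\vee=\Hom(Q,M^\vee)$. The group $\Gamma$ acts on $B$ through $\bar\Gamma=\Gamma/(\Gamma_{k_1}\cap\ker\pi)$, which has a normal subgroup $\Sym(\ell)$ acting through $Q$. Every root is negated by a reflection, so $B^{\Sym(\ell)}=0$. Therefore the restriction maps
\[
H^1(\bar\Gamma,B)\to H^1(\Sym(\ell),B)\to H^1(\gen w,B)
\]
are injective, the second because $\gen w$ is a Sylow $\ell$-subgroup. By (G5) we have $\Sha^1(k,B)=0$, and (G4) completes the proof.
\end{proof}

\section{Dihedral and quaternion kernels}\label{dihedral}

For $\ell=2$ the Coxeter element acts as $-1$, so $1-w$ is multiplication by $2$. The local argument is similar to the previous one. The global argument needs more care, because of the real places and the Grunwald--Wang phenomenon.

\begin{prop}\label{two}
Let $N$ be a dihedral or generalized quaternion $2$-group of order at least $8$, and let $M$ be a cyclic subgroup of index $2$. Let $E$ be an extension by $N$ with $M\trianglelefteq E$. Suppose that a section $s_v$ is given at each real place $v$. Then $E$ has a section which is equivalent to $s_v$ at each real place.
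\end{prop}

\begin{proof}
By (G1) we may assume that $\operatorname{char}k\neq2$. Put $V=N/M^2\cong C_2\times C_2$.

The group $E$ acts on $M^\vee$, by conjugation on $M$ and through $\Gamma$ on the roots of unity. Reducing this action modulo $4$, we obtain a character $\varepsilon\colon E\to\{\pm1\}$. It is trivial on $M$ and non-trivial on $N$, so $E/M\cong\Gamma\times\{\pm1\}$. For $y\in\Hom(\Gamma,\pm1)$, let $E_y$ be the preimage in $E$ of the graph of $y$. It is an extension by a module $M_y$, with class $o_y$. The group $\Gamma$ acts on $M_y^\vee$ by $y\omega$, where $\omega\equiv1\pmod4$ does not depend on $y$. In particular $\omega(\Gamma)$ is cyclic.

\setcounter{step}{0}
\begin{step}
We find a section $s_0$ of $E/M^2$ lying over $y=1$.
\end{step}

An element of $N\setminus M$ normalizes $E_1$ and inverts $M$, so $2o_1=0$. We have $M_1/M_1^4\cong\mu_4$. The image of $o_1$ in $H^2(k,M/M^2)=\Br(k)[2]$ is twice its image in $H^2(k,\mu_4)=\Br(k)[4]$. Hence it is zero, as required.

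\begin{step}
We treat the case where $k$ is local.
\end{step}

If $y\ne1$, some element of $\Gamma$ acts on $M_y^\vee$ by a scalar congruent to $3$ modulo $4$. By (G3), the map $H^2(k,M_y)\to H^2(k,M/M^2)$ is then an isomorphism. Thus
\begin{equation}\label{test}
\text{if $y\neq1$ lifts to a section of $E/M^2$, then it lifts to a section of $E$.}
\end{equation}
By Step 1, the characters that lift to $E/M^2$ form the image of $H^1(k,V)\to H^1(k,\pm1)$. This image has index at most $|H^2(k,M/M^2)|=2$ in a group of order at least $4$. So it contains some $y\neq1$.

\medskip
From now on $k$ is global. Let $\Sigma$ be a non-empty finite set containing the archimedean places, the dyadic places, and the places where $E$ or $s_0$ ramifies. Using Step 2, we extend the given family to a family of sections $s_v$ for all $v\in\Sigma$.

It suffices to find $y$ with $o_y=0$ which equals $\varepsilon\circ s_v$ on $\Gamma_v$ for all $v\in\Sigma$. Indeed, $s_v$ is then a local section of $E_y$, and by (G2) a section of $E_y$ can be adjusted to match $s_v$ at the real places.

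\begin{step}
We find $y$ when $\Gamma$ acts trivially on $V$.
\end{step}

Choose $v_0\notin\Sigma$ whose Frobenius generates $\omega(\Gamma)$. By weak approximation, there is a character $y$ with the required restrictions on $\Sigma$ which is ramified at $v_0$. For every $v$ the map $H^1(k_v,V)\to H^1(k_v,\pm1)$ is onto. So $o_y$ vanishes at each $v\notin\Sigma$: by \eqref{test} if $y$ is non-trivial on $\Gamma_v$, and because everything is unramified otherwise. Thus $o_y\in\Sha^2(k,M_y)$.

The image of $\Gamma_{v_0}$ in $\Aut(M_y^\vee)$ is $\gen{-1}\times\omega(\Gamma)$, which is the whole image of $\Gamma$. Hence $\Sha^2(k,M_y)=0$ by (G5) and (G4).

\begin{step}
When $\Gamma$ acts non-trivially on $V$, we find a section of $E/M^2$ which lifts to $E$ at every place.
\end{step}

Here $V$ is induced from the trivial module $\Z/2$ over a quadratic extension $k'/k$. So $H^1(k,V)=k'^\times/k'^{\times2}$, and the map to $H^1(k,\pm1)$ is the norm. Comparing $s_v$ with $s_0$, we obtain square classes $z_u$ at the places $u$ of $k'$ above $\Sigma$. The group
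\[
\mathbb A_{k'}^\times\Big/k'^\times\prod_{u\mid\Sigma}k_u'^{\times2}\prod_{u\nmid\Sigma}\mathcal O_u^\times
\]
is finite. By class field theory and Chebotarev's theorem, each of its classes contains a prime outside $\Sigma$ which is split over $k$. Hence there is $z\in k'^\times$ which lies in all the classes $z_u$ and is a unit outside $\Sigma$, except at one split prime, where it has valuation $1$. Let $v_0$ be the place of $k$ below this prime.

Let $s$ be the twist of $s_0$ by $z$. It lies over the character $y$ given by the norm of $z$, and $y$ is ramified at $v_0$. Let $o\in H^2(k,M_y^2)$ be the obstruction to lifting $s$ to $E$. It vanishes on $\Sigma$ by construction, and outside $\Sigma\cup\{v_0\}$ because $s$ is unramified there. Since $y$ is non-trivial at $v_0$, the group $H^0(k_{v_0},(M_y^2)^\vee)$ has order $2$. Its generator is the unique involution of a cyclic group, so it is fixed by $\Gamma$. By (G3) and the sum formula in (G4), $o$ vanishes at $v_0$ too.

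\begin{step}
We show that $o_y=0$ for the character $y$ of Step 4.
\end{step}

The class $o_y$ is the image of $o$ under $\Sha^2(k,M_y^2)\to\Sha^2(k,M_y)$. Put $B=M_y^\vee$. By (G4), it is enough to prove that $\Sha^1(k,B)$ maps to zero in $H^1(k,B/B[2])$.

Let $\bar\Gamma$ be the image of $\Gamma$ in $\Aut(B)=(\Z/|M|)^\times$. If $\bar\Gamma$ is cyclic, then $\Sha^1(k,B)=0$ by (G5). Otherwise $-1\in\bar\Gamma$. By (G5), an element of $\Sha^1(k,B)$ is then represented by a cocycle $f$ on $\bar\Gamma$ with $f(-1)=0$. Expanding $f((-1)g)=f(g(-1))$, we get $-f(g)=f(g)$. So $f$ takes its values in $B[2]$.
\end{proof}

\section{Linear and unitary groups}\label{linear}

We write $\GL_n^\epsilon(q)$ for $\GL_n(q)$ if $\epsilon=1$, and for the unitary group with respect to an orthonormal basis if $\epsilon=-1$. Its determinants form a cyclic group $M$ of order $q-\epsilon$, whose Sylow $\ell$-subgroup we denote by $M_\ell$. Here $\Theta$ is generated by the entrywise $p$-th power map and the inverse transpose map. For $n\geq3$, the group $\PGL_n^\epsilon(q)\rtimes\Theta$ acts faithfully on $\SL_n^\epsilon(q)$. An extension by $\SL_n^\epsilon(q)$ is \emph{standard} if it acts on its kernel through this group. For $n\le2$ every extension is called standard.

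\begin{lemma}\label{oddn}
If $n$ is odd, every standard extension $E$ by $\SL^\epsilon_n(q)$ is split at infinity.
\end{lemma}

\begin{proof}
We may assume that $n\geq3$. The group $D=M/M^n$ has odd order, so every involution of $D\rtimes\Theta$ is conjugate into $\Theta$. Hence $c_v$ lifts to some $x\in E$ acting as an automorphism of order at most $2$. Then $x^2$ lies in the centre of $\SL_n^\epsilon(q)$, which has odd order. So an odd power of $x$ is an involution.
\end{proof}

\begin{prop}\label{sl}
Suppose that $n$ is odd, or that $4\mid q-\epsilon$, or that $n=2$ and $q$ is odd. Then every standard extension $E$ by $N=\SL_n^\epsilon(q)$ which is split at infinity has a section.
\end{prop}

\begin{proof}
We use induction on $n$, for all fields $k$ at once. The case $n=1$ is trivial.

\setcounter{step}{0}
\begin{step}
We treat the case $n=2$.
\end{step}

Here $q$ is odd and $N\cong\SL_2(q)$. Let $T\le N$ be cyclic of order $q\pm1$, with the sign chosen so that $4$ divides $|T|$. All such subgroups are conjugate. Let $P$ be a Sylow $2$-subgroup of $N_N(T)$. It is generalized quaternion, self-normalizing in $N_N(T)$, and of odd index in $N$. By the Frattini argument, applied twice, $N_E(T)\cap N_E(P)$ is an extension by $P$, and it normalizes $T\cap P$. Now apply Lemma \ref{descent}(1) and Proposition \ref{two}.

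\begin{step}
For $n\geq3$, we pass to a group of block monomial matrices.
\end{step}

Write $n=a\ell$, where $\ell$ is the least prime divisor of $n$. Let $X$ be the group of elements $\diag(g_1,\dots,g_\ell)\pi$ of $\GL_a^\epsilon(q)\wr\Sym(\ell)$ such that $\det g_i/\det g_j\in M_\ell$ for all $i,j$. It contains the scalars, is $\Theta$-invariant, and satisfies $\det X=M$. Hence the preimage $E_X$ in $E$ of $(X/\text{scalars})\rtimes\Theta$ is an extension by $N_X=X\cap N$. The subgroup $B=\SL_a^\epsilon(q)^\ell$ is normal in $E_X$.

An element of $N_X/B$ is described by $\pi$ and by the determinants $m_i=\det g_i$, which satisfy $m_1\cdots m_\ell=\sgn(\pi)^a$.

If $\ell$ is odd, this forces $m_i\in\sgn(\pi)^aM_\ell$. So $N_X/B\cong(Q\otimes M_\ell)\rtimes\Sym(\ell)$. The kernel of the action of $E_X$ on the set of blocks acts on $Q\otimes M_\ell$ through its action on $M_\ell$. Thus Proposition \ref{odd} applies to $E_X/B$.

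If $\ell=2$, then $4\mid q-\epsilon$ and $m_1,m_2\in M_2$. The elements with $\pi=1$ form a cyclic group isomorphic to $M_2$, which is normal in $E_X/B$. The remaining elements invert it and have square $(-1)^a$. So $N_X/B$ is dihedral or generalized quaternion, and Proposition \ref{two} applies to $E_X/B$.

\begin{step}
If $\ell=2$, we show that $E_X$ is split at infinity.
\end{step}

Let $x\in E$ be an involution over $c_v$. Since $4\mid q-\epsilon$, the monomial group $M\wr\Sym(n)$ has odd index in $\GL_n^\epsilon(q)$. By Lemma \ref{descent}(1), we may assume that $x$ acts as a monomial matrix times an element of $\Theta$.

The permutation of the $2a$ coordinates induced by $x$ has order at most $2$. If it has no fixed point, it swaps two complementary subsets of size $a$. Otherwise it has at least two fixed points, and it stabilizes a subset of size $a$. After conjugating by a monomial matrix in $N$, we may therefore assume that $x$ acts as an element of $(\GL_a^\epsilon(q)\wr\Sym(2))\Theta$. As $X$ has odd index in this wreath product, Lemma \ref{descent}(1) shows that $x$ has an $N$-conjugate in $E_X$.

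\begin{step}
We construct the section.
\end{step}

By Propositions \ref{odd} and \ref{two}, the extension $E_X/B$ has a section. If $\ell=2$, we choose it to match the local sections from Step 3. Its preimage is an extension by $B$ which permutes the $\ell$ factors. Lemma \ref{wreath} reduces the problem to standard extensions by $\SL_a^\epsilon(q)$ over finite separable extensions of $k$. These are split at infinity, by Lemmas \ref{descent}(2) and \ref{wreath} if $\ell=2$, and by Lemma \ref{oddn} if $\ell$ is odd. They have sections by induction.
\end{proof}

\begin{thm}\label{typeA}
Theorem \ref{main} holds for $S=\PSL_n^\epsilon(q)$.
\end{thm}

\begin{proof}
By Theorem \ref{lmm}, we may assume that $q>2$, and that $q$ is odd if $n=2$. Under the hypotheses of Proposition \ref{sl}, the result follows from that proposition and Lemma \ref{cover}.

It remains to consider the case where $n\geq4$ is even and $4\nmid q-\epsilon$. Write $n=n_1n_2$, with $n_1$ a power of $2$ and $n_2$ odd. Let $u=\diag(-1,1,\dots,1)\in\GL^\epsilon_{n_1}(q)$, and let $Y\le\Aut(S)$ be generated by $\Theta$ and the image of $\gen u\otimes\GL^\epsilon_{n_2}(q)$. We have
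\[
\det(u^i\otimes g)=(-1)^i(\det g)^{n_1}\qquad\text{and}\qquad M=\gen{-1}\times M^{n_1}.
\]
Hence $Y$ maps onto $\Out(S)$ with kernel $\PSL^\epsilon_{n_2}(q)$. If $n_2=1$, we are done. Otherwise this kernel is simple, and the pullback of $Y$ along $\rho$ is an extension by it. As $n_2$ is odd, every involution in its outer automorphism group is conjugate into $\Theta$. So this extension has a section, by Proposition \ref{centreless} and the case already proved.
\end{proof}

\section{Notation for groups of Lie type}\label{lie}

Let $S$ be one of the groups in parts (2)--(4) of Theorem \ref{lmm}. Write $\tilde S=G^F$, where $G$ is a simply connected simple algebraic group with centre $Z$, and $F$ is a standard Frobenius map. Then ${\rm Inndiag}(S)=(G/Z)^F$ and $D=H^1(F,Z)$.

We number the simple roots as in Bourbaki. Let $L$ be the standard Levi subgroup given by the set $J$ in Table \ref{levi}, and put $H=[L,L]$. For type $D_n$ this is the block decomposition of \cite{CLN}. The same Levi subgroups occur in the theory of almost commuting pairs \cite{BFM}.

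\begin{table}[h]
\caption{\label{levi}The set $J$ and generators of $Z$. We write $h_i=h_{\alpha_i}(-1)$, and $\zeta_r$ is a primitive $r$-th root of unity.}
\begin{tabular}{lll}
\toprule
$G$ & $J$ & generators of $Z$\\
\midrule
$B_n$ & $n$ & $h_n$\\
$C_n$ & odd $i$ & $h_1h_3h_5\cdots$\\
$D_n$, $n$ even & odd $i$, and $n$ & $h_1h_3\cdots h_{n-3}h_{n-1}$,\quad $h_1h_3\cdots h_{n-3}h_n$\\
$D_n$, $n$ odd & odd $i$, and $n-1$ & $h_1h_3\cdots h_{n-2}\,h_{\alpha_{n-1}}(\zeta_4)h_{\alpha_n}(-\zeta_4)$\\
$E_6$ & $1,3,5,6$ & $h_{\alpha_1}(\zeta_3)h_{\alpha_3}(\zeta_3^2)h_{\alpha_5}(\zeta_3)h_{\alpha_6}(\zeta_3^2)$\\
$E_7$ & $2,5,7$ & $h_2h_5h_7$\\
\bottomrule
\end{tabular}
\end{table}

The generators of $Z$ are those of \cite[Section 1.12]{GLS}, and they show that $Z\le H$. The set $J$ is stable under all symmetries of the Dynkin diagram, so $L$ and $H$ are stable under $F$ and $\Theta$. Since $G$ is simply connected, $H$ is a direct product of special linear groups. The group $H^F$ is a direct product of groups of the following kinds:
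\begin{equation}\label{factors}
\SL_2(q^e)\ \text{ with $q$ odd},\qquad \SL_3(q^e),\qquad \SL_4(q)\ \text{ with }4\mid q-1.
\end{equation}
The last one occurs only for $D_n(q)$ with $n$ odd, where $q$ is an odd square.

Put $Y_L=(L/Z)^F\rtimes\Theta$ and $Y_H=(H/Z)^F\rtimes\Theta$. By Lang's theorem we have an exact sequence
\[
1\to Z^F\to H^F\to(H/Z)^F\to H^1(F,Z)\to1,
\]
and the same holds for $L$. Hence $Y_H$ and $Y_L$ map onto $\Out(S)$, with kernels $H^F/Z^F$ and $L^F/Z^F$ respectively.

\section{$B_n(q)$, $C_n(q)$, $D_n(q)$, ${}^2D_n(q)$, $E_6(q)$, ${}^2E_6(q)$, $E_7(q)$}\label{rest}

We keep the notation of Section \ref{lie}. Let $\lambda$ be a generator of $\F_q^\times$. We first move the real conditions into $Y_L$.

\begin{lemma}\label{involutions}
If $\bar x\in\Out(S)$ is the image of an element $x\in\Aut(S)$ with $x^2=1$, then it is the image of an element $y\in Y_L$ with $y^2=1$.
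\end{lemma}

\begin{proof}
Since $Y_L$ maps onto $\Out(S)$, we may replace $\bar x$ by a conjugate. In particular, we are done if $\bar x$ is conjugate into $\Theta$. This is always so in type $E_6$, where $|D|=3$. By \cite[Proposition 4.9.1]{GLS}, it is also so if the image of $x$ in $\Theta$ is a field or graph-field automorphism of order $2$. Thus we may assume that $p$ is odd, and that $\bar x\in D$ or, in type $D_n$, that $\bar x\in D\tau$. Here $\tau$ is the graph automorphism exchanging $\alpha_{n-1}$ and $\alpha_n$.

Suppose that $S$ is untwisted and $1\ne\bar x\in D$. Then $F$ acts trivially on $Z$, and $\bar x$ corresponds to an involution $z\in Z=H^1(F,Z)$. Embed $\SL_2$ diagonally in the factors of $H$ in which $z$ is non-trivial, using two equal blocks in a factor $\SL_4$. This sends $-1$ to $z$. The involution $\left(\begin{smallmatrix}0&-\lambda\\1&0\end{smallmatrix}\right)$ of $\PGL_2(q)\setminus\PSL_2(q)$ then gives the required element of $(H/Z)^F$.

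For $D_n(q)$ with $n$ even, every involution in $D\tau$ is conjugate to $\tau$. Two cases remain, and in both we use the natural module, as in \cite{CLN}. Write it as $U_1\perp\dots\perp U_t\perp V_0$. Each $U_i$ is a sum of two totally singular $2$-spaces, and $V_0$ has dimension $4$ if $n$ is even and $6$ if $n$ is odd. The group $Y_L$ contains the image of every similitude that stabilizes all these $2$-spaces. With respect to a hyperbolic basis of $U_i$, put
\[
b=\begin{pmatrix}0&\lambda\\1&0\end{pmatrix},\qquad X_1=\diag(b,\lambda\,{}^tb^{-1}).
\]
Then $X_1$ has multiplier $\lambda$, and $X_1^2=\lambda$. Recall that a similitude with multiplier $\mu$ is proper if its determinant is $\mu^n$, and improper otherwise.

Let $S=D_n(q)$ with $n$ odd. The elements of $D\tau$ not conjugate to $\tau$ form a single class, consisting of the images of the improper similitudes with non-square multiplier. One such similitude is $X_1\oplus\dots\oplus X_1\oplus b$, where $b$ acts on the last hyperbolic plane. Its square is the scalar $\lambda$.

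Let $S={}^2D_n(q)$ with $n$ even. Here $D\gen\tau\cong C_2\times C_2$, and the class of a similitude is determined by whether it is proper and whether its multiplier is a square. Suppose that $g$ has non-square multiplier $\mu$ and that $g^2$ is scalar. Then $g^2=\pm\mu$. If $g^2$ were a square in $\F_q$, the two eigenspaces of $g$ would be complementary and totally singular, which is impossible in a space of minus type. So $g$ has characteristic polynomial $(X^2\mp\mu)^n$, and is proper.

It follows that the only involution of $D\tau$ that lifts is $\tau$. We are left with the generator of $D$. Identify $V_0$ with $\F_{q^4}$, with quadratic form $v\mapsto\operatorname{Tr}_{\F_{q^2}/\F_q}(v^{q^2+1})$, and let $X_0$ be multiplication by $\sqrt\lambda\in\F_{q^2}$. Then $X_1\oplus\dots\oplus X_1\oplus X_0$ has multiplier $\lambda$ and square $\lambda$, so it induces the required involution.
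\end{proof}

\begin{thm}\label{others}
Theorem \ref{main} holds for the groups in parts (2)--(4) of Theorem \ref{lmm}.
\end{thm}

\begin{proof}
By Lemma \ref{involutions}, for each real place $v$ we can choose $x_v\in Y_L\cap\rho(c_v)$ with $x_v^2=1$. Let $E$ be given by Lemma \ref{cover}. Let $E_H\le E_L$ be the preimages of $Y_H\le Y_L$ in $E$. They are extensions by $H^F$ and $L^F$, and $E_L$ is split at infinity.

The quotient $E_L/H^F$ is an extension by the abelian group $L^F/H^F$, and $E_H/H^F$ is the image of a section. By (G2), we can modify this section so that it matches the local sections of $E_L$ at the real places. By Lemma \ref{descent}(2), its preimage is an extension by $H^F$ which is split at infinity.

This extension permutes the factors \eqref{factors}, and all automorphisms of these factors are standard. By Lemma \ref{wreath} and Proposition \ref{sl}, it has a section. This is also a section of $E$.
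\end{proof}

\section{The Tits group}\label{sectits}

\begin{thm}\label{tits}
Theorem \ref{main} holds for $S={}^2F_4(2)'$.
\end{thm}

\begin{proof}
By \cite{Atlas}, we have $|\Out(S)|=2$, and $S$ has a single class of maximal subgroups $R\cong\PSL_2(25)$. We may assume that $\Aut(S)$ does not split over $S$, so that $\rho(c_v)=1$ for every real place $v$. By the Frattini argument, $N_{\Aut(S)}(R)$ maps onto $\Out(S)$ with kernel $R$. Its pullback along $\rho$ is an extension by $R$ which is split at infinity. It has a section by Proposition \ref{centreless} and Theorem \ref{typeA}.
\end{proof}

Together with Corollary \ref{split} and Theorems \ref{typeA} and \ref{others}, this proves Theorem \ref{main}.

\section{Proof of Corollaries \ref{kernels} and \ref{homog}}\label{cors}

\begin{proof}[Proof of Corollary \ref{kernels}]
Let $E$ be the associated extension by $N$. In case (1), $E$ permutes the simple factors of $N$. If $E$ is split at infinity, then so are the extensions $E_i$ of Lemma \ref{wreath}. These have sections by Proposition \ref{centreless} and Theorem \ref{main}, so $E$ has a section. The converse is clear.

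In case (2) we use induction on $|N|$. Let $B\le N$ be a minimal normal subgroup of $E$. It is a direct product of non-abelian simple groups. By induction $E/B$ has a section. The preimage of this section is an extension by $B$, and it has a section by (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{homog}]
Fix $x\in X(\bar k)$, and put
\[
E=\{(g,\sigma)\in\SL_n(\bar k)\rtimes\Gamma: g\,\sigma(x)=x\}.
\]
This is an extension of $\Gamma$ by the stabilizer $N$ of $x$.

Suppose that $X(k_v)\neq\emptyset$ for a real place $v$. Then $X$ also has a point over the real closed field fixed by $c_v$. Write this point as $hx$, with $h\in\SL_n(\bar k)$. The element $(h^{-1}c_v(h),c_v)$ is an involution of $E$. So in both cases the proof of Corollary \ref{kernels} gives a section $\sigma\mapsto(g_\sigma,\sigma)$ of $E$.

The map $\sigma\mapsto g_\sigma$ is a cocycle, and $H^1(k,\SL_n)$ is trivial. Hence $g_\sigma=h^{-1}\sigma(h)$ for some $h\in\SL_n(\bar k)$. For all $\sigma\in\Gamma$ we obtain $\sigma(hx)=hg_\sigma\sigma(x)=hx$, so $hx\in X(k)$.
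\end{proof}

\end{document}
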